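\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Which L\'evy processes regularize every bounded drift?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which L\'evy processes can replace Brownian motion in the theorems of
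Zvonkin, Veretennikov and Davie on SDEs with bounded measurable drift. Let $a(r)$ be
the smallest eigenvalue of the covariance matrix of the Gaussian part and the jumps of
size at most $r$. Assume that $a(r)\geq c r^{2-\alpha}$ for some $\alpha>1$. Then
path-by-path uniqueness holds for every bounded measurable drift, and the solutions form
a flow of homeomorphisms, if and only if $\int_0^1a(r)\,\dd r/r=\infty$. If $d\geq2$ and
the noise has comparable strength in all directions, the same test decides pathwise
uniqueness and strong existence. For pure jump noise it then reads
$\int_{|z|\leq1}|z|^2\log(1/|z|)\,\nu(\dd z)=\infty$. In particular, in every dimension
there are pure jump L\'evy processes that regularize all bounded measurable drifts. The
resulting flows need not be weakly differentiable.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results}
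Let $Z$ be a L\'evy process in $\R^d$ with Gaussian covariance $A$ and L\'evy measure
$\nu$. Given a bounded Borel map $b:\R_+\times\R^d\to\R^d$, consider the equation
\begin{equation}\label{SDE}
X_t=x+\int_s^tb(u,X_u)\,\dd u+Z_t-Z_s,\qquad t\geq s .
\end{equation}
If $Z$ is a Brownian motion, nothing more has to be asked of $b$. There is a unique
strong solution by the theorem of Zvonkin and Veretennikov \cite{Zvo,Ver}. Davie
\cite{Dav} showed that, for almost every path of $Z$, it is the only solution of the
deterministic equation \eqref{SDE}. The solutions also form a flow of Sobolev
homeomorphisms \cite{MNP}.

For $\alpha$-stable-like noise, whose L\'evy measure may be singular, Zhao \cite{Zhao}
obtained stochastic flows and Malliavin differentiability, together with Davie's
uniqueness in the stable case. The price is that $b$ must be H\"older continuous of order
$\beta>1-\alpha/2$. This price tends to zero as $\alpha\to2$, but it never vanishes.
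Which L\'evy processes, then, regularize \emph{every} bounded drift? Is a Gaussian part
necessary? We answer the first question by an integral test, and the test shows that the
answer to the second is no.

For $r\in(0,1]$ put
\[
\Sigma(r):=A+\int_{|z|\leq r}z\otimes z\,\nu(\dd z),\qquad
a(r):=\min_{|\theta|=1}\theta\cdot\Sigma(r)\theta .
\]
The function $a$ is nondecreasing. We use the following conditions.
\begin{enumerate}[leftmargin=1.2cm]
\item[(A$_1$)] There are $\alpha\in(1,2]$ and $c_0>0$ such that
$a(r)\geq c_0r^{2-\alpha}$ for all $r\in(0,1]$.
\item[(A$_2$)] There is $\Lambda$ such that $\tr\Sigma(r)\leq\Lambda a(r)$ for all
$r\in(0,1]$.
\end{enumerate}
Condition (A$_1$) is the nondegeneracy assumption of \cite{Zhao}, with $\alpha>1$ and
without the matching upper bound. It implies uniqueness in law for every bounded drift
(Lemma \ref{Le-law}). Condition (A$_2$) holds if $Z$ is isotropic or has independent,
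identically distributed coordinates. We never assume that $\nu$ is symmetric or has a
density. The test is
\begin{equation}\label{Test}
\int_0^1a(r)\,\frac{\dd r}{r}=\infty .
\end{equation}

\begin{theorem}\label{Th-pos}
Assume {\rm(A$_1$)} and \eqref{Test}, and let $b$ be bounded and Borel. For almost every
path of $Z$, equation \eqref{SDE} has exactly one solution $t\mapsto X_{s,t}(x)$ for
every $(s,x)\in\R_+\times\R^d$. This solution is adapted to $Z$, and the maps $X_{s,t}$
form a flow of homeomorphisms of $\R^d$. In particular, strong existence and pathwise
uniqueness hold.
\end{theorem}

The converse needs no assumption on the noise.

\begin{theorem}\label{Th-neg}
Let $Z$ be any L\'evy process in $\R^d$, and take $s=0$.
\begin{enumerate}[label={\rm(\alph*)},leftmargin=0.9cm]
\item If \eqref{Test} fails, there is a bounded continuous $b$ with the following
property. Almost surely, \eqref{SDE} has two different solutions for some $x$, and there
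is no family of homeomorphisms $(X_t)_{t\geq0}$ of $\R^d$ such that $t\mapsto X_t(x)$
solves \eqref{SDE} for all $x$.
\item Suppose that $d\geq2$, $A=0$ and
$\int_{|z|\leq1}|z|^2\log(1/|z|)\,\nu(\dd z)<\infty$. Then there is a bounded,
continuous, divergence-free $b$ for which pathwise uniqueness fails at $x=0$. If
{\rm(A$_1$)} holds, this equation has a weak solution, unique in law, and no strong
solution.
\end{enumerate}
\end{theorem}

Together the two theorems give the classification.

\begin{corollary}\label{Cor}
Under {\rm(A$_1$)}, the following are equivalent in every dimension.
\begin{enumerate}[label={\rm(\roman*)},leftmargin=0.9cm]
\item The test \eqref{Test} holds.
\item For every bounded Borel $b$, almost surely \eqref{SDE} is uniquely solvable for
all $(s,x)$.
\item For every bounded Borel $b$, almost surely there is a flow of homeomorphisms whose
trajectories solve \eqref{SDE}.
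\end{enumerate}
If in addition $d\geq2$ and {\rm(A$_2$)} holds, they are also equivalent to each of the
following.
\begin{enumerate}[label={\rm(\roman*)},leftmargin=0.9cm,start=4]
\item Pathwise uniqueness holds for every bounded Borel $b$ and every starting point.
\item A strong solution exists for every bounded Borel $b$ and every starting point.
\item Either $A\neq0$, or $\displaystyle\int_{|z|\leq1}|z|^2\log\frac1{|z|}\,\nu(\dd z)=\infty$.
\end{enumerate}
\end{corollary}

\begin{example}
Let $\gamma>0$ and $A=0$, and let $\nu$ be one of the measures
\[
\frac{\1_{\{|z|\leq1\}}\,\dd z}{|z|^{d+2}\log^{1+\gamma}(\e/|z|)},
\qquad\qquad
\sum_{k\geq1}\sum_{i=1}^d\frac{4^k}{k^{1+\gamma}}\,\delta_{2^{-k}e_i}.
\]
In both cases $a(r)\asymp\log^{-\gamma}(\e/r)$, and (A$_1$) and (A$_2$) hold. If
$\gamma\leq1$, this pure jump process regularizes every bounded measurable drift. If
$\gamma>1$ and $d\geq2$, some bounded continuous drift admits no strong solution.
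\end{example}

One part of the Brownian theory does require a Gaussian component.

\begin{theorem}\label{Th-sing}
Assume {\rm(A$_1$)} and \eqref{Test}, and suppose that $A$ is degenerate. Then there are
a bounded continuous $b$ and a time $T$ such that
$X_{0,T}\notin W^{1,1}_{\rm loc}(\R^d;\R^d)$ almost surely.
\end{theorem}

\begin{remark}
\begin{enumerate}[leftmargin=0.9cm]
\item If $A$ is nondegenerate, the flow is weakly differentiable. This follows from
\cite{MNP} after conditioning on the jumps.
\item The condition $d\geq2$ is needed for (iv). On the line the maximum of two solutions
is a solution, so uniqueness in law implies pathwise uniqueness. By Theorem
\ref{Th-neg}(a), a scalar equation with $\alpha$-stable noise, $1<\alpha<2$, can
therefore be strongly well posed and yet have no flow of homeomorphisms.
\item Our results concern additive noise and time-dependent drifts, which is the setting
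of \cite{Dav}. We do not treat multiplicative noise. We also do not determine the exact
test for time-independent drifts, or the exact test for (iv) when (A$_2$) fails.
\end{enumerate}
\end{remark}

\subsection{Background and main approach}
For symmetric stable noise on the line, Tanaka, Tsuchiya and Watanabe \cite{TTW} proved
pathwise uniqueness with bounded measurable drift when $\alpha>1$. Athreya, Butkovsky
and Mytnik \cite{ABM} later allowed distributional drifts. In higher dimensions, Priola
\cite{Pri12} introduced the condition $\beta>1-\alpha/2$. It was extended to wider classes
of noises and coefficients in \cite{CSZ,CZZ,Zhao,TW}, and X.~Zhang \cite{Zha13} treated
fractional Sobolev drifts. Path-by-path uniqueness for L\'evy noise with H\"older drift
is due to Priola \cite{Pri18}. All of these multidimensional results require some
smoothness of $b$. We know of no earlier pure jump L\'evy process in dimension $d\geq2$
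for which strong well-posedness was shown for all bounded measurable drifts.

In the other direction, Hess-Childs and Rowan \cite{HCR} recently showed that the
Brownian theorem fails for drifts of negative H\"older regularity. Their equations are
weakly well posed and have no strong solution, and they list the extension to stable
noise as an open problem. Luo and Zhao \cite{LZ} gave Brownian counterexamples in a
critical Lebesgue class.

The heuristic behind \eqref{Test} is as follows. Two solutions at distance $r$ feel the
small jumps as a Brownian motion of diffusivity $a(r)$. By scaling, a bounded drift can
then separate them at an exponential rate of order $1/a(r)$, and no faster. The time
needed to go from distance $0$ to distance $1$ is thus of order $\int_0^1a(r)\,\dd r/r$.
So \eqref{Test} is an Osgood condition, similar in spirit to the one in \cite{FZ}.

In view of Theorem \ref{Th-sing}, we cannot look for estimates on the derivative of the
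limiting flow. We work at one scale at a time. We mollify the drift at scale $2^{-n}$ and
replace the jumps smaller than $2^{-16n}$ by a Brownian motion, as is done in the
simulation of L\'evy processes \cite{AR,Fou}. Both changes produce errors that are
polynomially small in $2^{-n}$, uniformly over all solutions, adapted or not. The
Brownian flow amplifies these errors by only a small power of $2^n$ during a time of order
$n\,a(2^{-16n})$. Along a geometric sequence of values of $n$, these times have an infinite
sum exactly when \eqref{Test} holds. The treatment of null sets follows Davie \cite{Dav},
and the averaging estimate is in the spirit of Catellier and Gubinelli \cite{CG}.
Comparing an arbitrary solution with a flow by a telescoping sum is an idea of
Shaposhnikov \cite{Sha}.

For the converse we use a random drift whose scale becomes finer as $t\downarrow0$, a
strategy we take from \cite{HCR}. Its building blocks are sine flows with random phases
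\cite{Pie}, and we control separations by their small positive and negative moments, as
in \cite{BS}. To reach the exact test, each frequency $R$ has to be used for the whole
range of separations from a high power of $1/R$ up to $1/R$.

Section \ref{S2} collects estimates for the L\'evy semigroup and for Brownian flows.
Section \ref{S3} studies the random ODE and proves Theorem \ref{Th-pos}. The remaining
results are proved in Section \ref{S4}.

\section{Preliminary}\label{S2}

Write $\E\e^{\ii\xi\cdot Z_t}=\e^{-t\psi(\xi)}$ and $P_tf(x)=\E f(x+Z_t)$. For
$r\in(0,1]$ we split
\[
Z=M^r+Z^r ,
\]
where $M^r$ is the sum of the Gaussian part and the compensated jumps of size at most
$r$. The two L\'evy processes are independent, and $M^r_t$ is centered with covariance
$t\Sigma(r)$. A weak solution of \eqref{SDE} is a solution adapted to a filtration with
respect to which $Z$ is a L\'evy process. It is strong if it is adapted to the completed
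filtration of $Z$.

\subsection{Dyadic blocks and the semigroup}
Let $\Delta_j$, $j\geq-1$, be the usual Littlewood--Paley blocks, and let
$S_n=\sum_{j<n}\Delta_j$ (see \cite{BCD}). For $j\geq0$ the kernel $h_j$ of $\Delta_j$ is
$2^{jd}h_0(2^j\cdot)$, and its Fourier transform is supported in
$\{2^{j-1}\leq|\xi|\leq2^{j+1}\}$. If $\hat g$ is supported in $\{|\xi|\leq2^{j+1}\}$,
Bernstein's inequalities give
\begin{equation}\label{Bern}
\|g\|_\infty\leq C2^{jd/p}\|g\|_p,\qquad\|\nabla g\|_\infty\leq C2^j\|g\|_\infty .
\end{equation}
Whenever (A$_1$) is assumed, we fix $\alpha'\in(1,\alpha)$.

\begin{lemma}\label{Le-semi}
Assume {\rm(A$_1$)}. For $1\leq p\leq\infty$, $j\geq0$ and $t\geq2^{-\alpha'j}$,
\begin{equation}\label{decay}
\|P_t\Delta_jf\|_p\leq C4^{-j}\|f\|_p .
\end{equation}
Moreover, $\|\nabla P_tf\|_\infty\leq Ct^{-1/\alpha'}\|f\|_\infty$ for $t\in(0,1]$.
\end{lemma}

\begin{proof}
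Convolution with a probability measure is a contraction on $L^p$. So for \eqref{decay} we
may assume that $t=2^{-\alpha'j}$ and $Z=M^1$. Since $1-\cos w\geq w^2/3$ on $[-1,1]$,
\[
\operatorname{Re}\psi(\xi)\geq\tfrac13|\xi|^2a(1\wedge|\xi|^{-1})\geq c|\xi|^\alpha,
\qquad|\xi|\geq\tfrac12 .
\]
The kernel $k(x)=\E h_j(x+M^1_t)$ of $P_t\Delta_j$ therefore satisfies
\[
\|k\|_2\leq C2^{jd/2}\exp\big(-c2^{(\alpha-\alpha')j}\big),\qquad
\int|x||k(x)|\,\dd x\leq C .
\]
Splitting at $|x|=4^j$ gives $\|k\|_1\leq C2^{jd}\|k\|_2+C4^{-j}\leq C4^{-j}$, which
proves \eqref{decay}. For the gradient, use
$\|\nabla P_tf\|_\infty\leq C\sum_j2^j\|P_t\Delta_jf\|_\infty$. Apply \eqref{decay} when
$2^j\geq t^{-1/\alpha'}$, and the bound $C\|f\|_\infty$ for the other $j$.
\end{proof}

\begin{lemma}\label{Le-law}
Under {\rm(A$_1$)}, uniqueness in law holds for \eqref{SDE} for every bounded Borel $b$.
\end{lemma}

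\begin{proof}
Let $X,X'$ be weak solutions whose laws agree up to time $s_0$. Let $F$ be a bounded
functional of the path up to time $s_0$. For $t\geq s_0$ put
$\mu_t=\E[F(X)\1_{\{X_t\in\cdot\}}]$, and define $\mu'_t$ in the same way. For
$g\in C_b^\infty$, It\^o's formula applied to $P_{t-u}g(X_u)$ gives
\[
(\mu_t-\mu_t')(g)=\int_{s_0}^t(\mu_u-\mu_u')\big(b(u,\cdot)\cdot\nabla P_{t-u}g\big)\,\dd u .
\]
By Lemma \ref{Le-semi}, the number $m=\sup_{s_0\leq t\leq s_0+\eta}\|\mu_t-\mu'_t\|_{TV}$
satisfies $m\leq C\|b\|_\infty\eta^{1-1/\alpha'}m$ for $\eta\leq1$. Hence $m=0$ for a
small $\eta$ that does not depend on $s_0$ or $F$. The argument uses only that $F$ is a
bounded functional of the past and that $\mu_{s_0}=\mu'_{s_0}$. Repeating it over
successive times identifies all finite-dimensional distributions.
\end{proof}

\subsection{Brownian flows and Gaussian approximation}
We use the following a priori estimate of Mohammed, Nilssen and Proske \cite{MNP}. For
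each $p\geq1$ there is a constant $C_p\geq2$, depending only on $d$ and $p$, with this
property. If $W$ is a standard Brownian motion and $g\in C_c^\infty(\R^{1+d};\R^d)$
satisfies $|g|\leq1$, then the solution of $\dd Y_t=g(t,Y_t)\,\dd t+\dd W_t$, $Y_0=x$,
satisfies
\begin{equation}\label{MNP}
\sup_{x\in\R^d}\ \sup_{t\leq1}\ \E|\nabla Y_t(x)|^p\leq C_p .
\end{equation}
By mollification, truncation and Fatou's lemma, \eqref{MNP} extends to Borel $g$ with
$|g|\leq1$ whose first and second derivatives in $x$ are bounded.

\begin{lemma}\label{Le-BM}
Let $g$ be Borel, with $|g|\leq K$ and with bounded first and second derivatives in $x$.
Let $B$ be a Brownian motion whose covariance matrix is at least $aI$, where $a>0$, and
let $V$ be a c\`adl\`ag process independent of $B$. Then the flow $\Phi_{s,t}$ of the ODE
$\dot y_t=g(t,y_t+B_t+V_t)$ satisfies
\[
\sup_x\E|\nabla\Phi_{s,t}(x)|^p\leq C_p^{\,1+K^2(t-s)/a}.
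\]
\end{lemma}

\begin{proof}
We may write $B=\sqrt a\,W+B'$ with $W,B',V$ independent. Condition on $(B',V)$. Then
$y+\sqrt a\,W$ solves an SDE with noise $\sqrt a\,W$ and a deterministic drift bounded by
$K$. Measure length in units of $a/K$ and time in units of $a/K^2$. The noise becomes
standard, the drift is bounded by $1$, and $\nabla\Phi$ is unchanged. In these units
$[s,t]$ is covered by at most $1+K^2(t-s)/a$ unit intervals. Apply \eqref{MNP} on each of
them, and use the chain rule and the independence of the increments of $W$.
\end{proof}

\begin{lemma}\label{Le-coupling}
Let $n\geq1$ and $r=2^{-16n}$. On an extension of the probability space there is a
Brownian motion $B$ with covariance $\Sigma(r)$, independent of $Z^r$, such that
\[
\sup_{t\leq1}\E|M^r_t-B_t|\leq C4^{-n},
\]
where $C$ does not depend on $n$.
\end{lemma}

\begin{proof}
The generators of $M^r$ and $B$ commute. By Taylor's formula, their difference applied to
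$f$ is at most $Cr\tr\Sigma(1)\|\nabla^3f\|_\infty$. Hence
\[
|\E f(M^r_h)-\E f(B_h)|\leq Chr\|\nabla^3f\|_\infty .
\]
For a $1$-Lipschitz $f$, mollify at scale $(hr)^{1/3}$ to get the bound $C(hr)^{1/3}$. By
Kantorovich duality, $M^r_h$ and $B_h$ can be coupled so that
$\E|M^r_h-B_h|\leq C(hr)^{1/3}$. Extend this to a coupling of the paths on $[0,h]$, and
concatenate independent copies, all independent of $Z^r$. For $t\leq1$ we obtain
\[
\E|M^r_t-B_t|\leq C\big(h^{-1}(hr)^{1/3}+h^{1/2}\big).
\]
Now take $h=2^{-4n}$.
\end{proof}

\section{A study of the random ODE}\label{S3}

Throughout this section we assume (A$_1$). With $y=X-Z$, equation \eqref{SDE} becomes
\begin{equation}\label{ODE}
y_t=y_s+\int_s^tb(u,y_u+Z_u)\,\dd u .
\end{equation}
Until the last step of the proof of Theorem \ref{Th-pos}, time is restricted to $[0,1]$
and $b$ has compact support. Put $b_n=S_nb$, where $S_n$ acts in $x$. Fix $K\geq1$ such
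that
\[
|b|\leq K,\qquad|b_n|\leq K,\qquad|\nabla b_n|\leq K2^n\qquad(n\geq0).
\]
All solutions of \eqref{ODE} are $K$-Lipschitz.

\subsection{Averaging along all Lipschitz curves}
For an interval $I\subset[0,1]$ and a bounded Borel function $f$, set
\[
[f]_I:=\sup_{y}\ \sup_{J\subset I}\Big|\int_Jf(u,y_u+Z_u)\,\dd u\Big| .
\]
Here $J$ runs over intervals, and $y$ runs over \emph{all} $K$-Lipschitz curves. If $f$
is continuous in $x$, then $[f]_I$ is a random variable. Let $\mathcal D_n$ be the
partition of $[0,1]$ into intervals of length $2^{-n}$, and put
\[
\kappa:=\frac{\alpha'-1}{8},\qquad p_0:=\frac d\kappa,\qquad
\|f\|_*:=\Big(\int_0^1\|f(u,\cdot)\|_{p_0}^2\,\dd u\Big)^{1/2}.
\]

\begin{lemma}\label{Le-avg}
For bounded Borel $f$ with compact support and $j\geq n\geq0$,
\[
\E\sum_{I\in\mathcal D_n}[\Delta_jf]_I\leq C2^{-\kappa j}\|f\|_* .
\]
\end{lemma}

\begin{proof}
Write $g_u=\Delta_jf(u,\cdot)$. Choose the two time scales
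\[
\tau=2^{-\alpha'j},\qquad h=2^{-\lceil(1+\alpha')j/2\rceil},
\]
so that $2^jh\leq2^{-4\kappa j}$ and $\tau/h\leq2\cdot2^{-4\kappa j}$. For a dyadic
interval $Q$ of length $h$, let $F_Q(x)=\int_Qg_u(x+Z_u)\,\dd u$.

An interval $J\subset I$ is a union of such intervals $Q$ and at most two shorter pieces.
On each $Q$ we replace $y$ by its value at the left endpoint. This gives
\[
[\Delta_jf]_I\leq\sum_{Q\subset I}\|F_Q\|_\infty+Kh\int_I\|\nabla g_u\|_\infty\,\dd u
+2\Big(h\int_I\|g_u\|_\infty^2\,\dd u\Big)^{1/2}.
\]
Sum over $I\in\mathcal D_n$. By \eqref{Bern} and the Cauchy--Schwarz inequality, the last
two terms contribute at most
\[
C2^{\kappa j}\big(2^jh+(2^nh)^{1/2}\big)\|f\|_*\leq C2^{-\kappa j}\|f\|_* .
\]

To estimate $F_Q$, write $F_Q=\sum_{i\geq0}\xi_i$, where $\xi_i$ is the integral over
$Q_i=Q\cap[i\tau,(i+1)\tau]$. Let $\|\cdot\|$ denote the norm of
$L^{p_0}(\Omega\times\R^d)$. Then
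\[
\|\xi_i\|^2\leq\tau\int_{Q_i}\|g_u\|_{p_0}^2\,\dd u .
\]
Let $(\mathcal F_t)$ be the filtration of $Z$. For $i\geq1$, the conditional expectation
\[
\bar\xi_i:=\E[\xi_i\,|\,\mathcal F_{(i-1)\tau}]
=\int_{Q_i}(P_{u-(i-1)\tau}\,g_u)(x+Z_{(i-1)\tau})\,\dd u
\]
satisfies $\|\bar\xi_i\|\leq C4^{-j}\int_{Q_i}\|f(u,\cdot)\|_{p_0}\,\dd u$ by
\eqref{decay}. The variables $\xi_i-\bar\xi_i$ with $i\geq1$ odd form a martingale
difference sequence, and so do those with $i\geq2$ even. The inequalities of Burkholder
and Minkowski therefore give
\[
\|F_Q\|\leq C\Big(\tau\int_Q\|g_u\|_{p_0}^2\,\dd u\Big)^{1/2}
+C4^{-j}\int_Q\|f(u,\cdot)\|_{p_0}\,\dd u .
\]
Since \eqref{Bern} applies to $F_Q$, we conclude that
\[
\E\sum_Q\|F_Q\|_\infty\leq C2^{\kappa j}\big((\tau/h)^{1/2}+4^{-j}\big)\|f\|_*
\leq C2^{-\kappa j}\|f\|_* .\qedhere
\]
\end{proof}

\begin{lemma}\label{Le-null}
Almost surely, for all $n\geq0$ and all intervals $I\subset[0,1]$,
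\[
[b-b_n]_I\leq\sum_{j\geq n}[\Delta_jb]_I .
\]
In particular, $[b-b_n]_{[0,1]}\to0$ almost surely.
\end{lemma}

\begin{proof}
The functions $b_m$ are uniformly bounded, and they converge to $b$ outside a Borel set
$N\subset[0,1]\times\R^d$ of measure zero. By dominated convergence, it suffices to show
that $[\1_N]_{[0,1]}=0$ almost surely.

If $f$ is continuous with compact support, then $S_mf\to f$ uniformly. So Lemma
\ref{Le-avg}, with \eqref{Bern} for the block $j=-1$, gives $\E[f]_{[0,1]}\leq C\|f\|_*$.
Let $U\supset N$ be relatively open, and choose such functions $f_m$ with
$0\leq f_m\uparrow\1_U$. By monotone convergence, $[\1_N]_{[0,1]}$ is at most
$\sup_m[f_m]_{[0,1]}$, and the expectation of this supremum is at most $C|U|^{1/p_0}$.
Now let $|U|\to0$. The last assertion follows from Lemma \ref{Le-avg} with $n=0$.
\end{proof}

\subsection{Stability at a single scale}
The next proposition is the main step. The constant in front of $n\,a(2^{-16n})$ is
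unimportant, but a loss of even a factor $\log n$ would change the test.

\begin{proposition}\label{Pr-scale}
There is $c>0$ such that, with $T_n:=c\,n\,a(2^{-16n})$, the following holds almost
surely for each $L\geq1$ and all sufficiently large $n$. If $y$ and $\tilde y$ solve
\eqref{ODE} on $[s,t]\subset[0,1]$ and take values in the ball $B_L$, then
\[
t-s\leq T_n\quad\text{and}\quad|y_s-\tilde y_s|\leq2^{-n}
\qquad\Longrightarrow\qquad|y_t-\tilde y_t|\leq2^{-\kappa n/10}.
\]
\end{proposition}

\begin{proof}
It is enough to treat a fixed $L$. Let $r=2^{-16n}$, and take $B$ from Lemma
\ref{Le-coupling}. We may realize these Brownian motions, for all $n$, on one product
extension of the probability space. The assertion involves only $Z$, so by Fubini's
theorem it suffices to prove it on this extension. Let $\Phi$ be the flow of
\[
\dot y_t=b_n(t,y_t+B_t+Z^r_t).
\]

\emph{Step 1: regularity of $\Phi$.} Let $p=8(d+4)/\kappa$, and set
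\[
H_n^p:=\sum_{u,v}\int_{B_{L+K}}|\nabla\Phi_{u,v}(x)|^p\,\dd x .
\]
The sum is over $u,v\in2^{-n}\mathbb Z\cap[0,1]$ with $0\leq v-u\leq T_n$. Choose $c$ so
that $C_p^{K^2c}=2$. Lemma \ref{Le-BM} gives $\E H_n^p\leq C4^n2^n$. By the
Borel--Cantelli lemma, $H_n\leq2^{4n/p}$ for all large $n$. Morrey's inequality then
gives, for all such pairs $u,v$,
\begin{equation}\label{Morrey}
|\Phi_{u,v}(x)-\Phi_{u,v}(x')|\leq C2^{4n/p}|x-x'|^{1-d/p},\qquad x,x'\in B_{L+K}.
\end{equation}

\emph{Step 2: local errors.} For $I\in\mathcal D_n$ put
\[
e_I:=\sum_{j\geq n}[\Delta_jb]_I+K2^n\int_I|M^r_u-B_u|\,\dd u .
\]
Lemmas \ref{Le-avg} and \ref{Le-coupling} give $\E\sum_Ie_I\leq C2^{-\kappa n}$. Hence,
almost surely,
\begin{equation}\label{errors}
\sum_{I\in\mathcal D_n}e_I\leq2^{-\kappa n/2}\qquad\text{for all large }n .
\end{equation}
Let $y$ be any solution of \eqref{ODE} on $I=[u,u+2^{-n}]$. By Lemma \ref{Le-null},
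\[
\Big|y_t-y_u-\int_u^tb_n(w,y_w+B_w+Z^r_w)\,\dd w\Big|\leq e_I,\qquad t\in I .
\]
Since $|\nabla b_n|\leq K2^n$, Gronwall's lemma yields
\begin{equation}\label{local}
|y_{u+2^{-n}}-\Phi_{u,u+2^{-n}}(y_u)|\leq\e^Ke_I .
\end{equation}

\emph{Step 3: telescoping.} Let $u_0<\dots<u_m$ be the points of $2^{-n}\mathbb Z$ in
$[s,t]$. If there are none, the assertion follows from the Lipschitz bound. Otherwise,
write
\[
y_{u_m}-\Phi_{u_0,u_m}(y_{u_0})=\sum_{i=1}^m\Big(\Phi_{u_i,u_m}(y_{u_i})
-\Phi_{u_i,u_m}\big(\Phi_{u_{i-1},u_i}(y_{u_{i-1}})\big)\Big).
\]
By \eqref{Morrey}, \eqref{local}, H\"older's inequality and \eqref{errors},
\[
|y_{u_m}-\Phi_{u_0,u_m}(y_{u_0})|\leq C2^{4n/p}\sum_Ie_I^{1-d/p}
\leq C2^{(4+d)n/p}\Big(\sum_Ie_I\Big)^{1-d/p}\leq C2^{-\kappa n/8}.
\]
The same bound holds for $\tilde y$. Also $|y_{u_0}-\tilde y_{u_0}|\leq(1+2K)2^{-n}$, so
\eqref{Morrey} gives
\[
|\Phi_{u_0,u_m}(y_{u_0})-\Phi_{u_0,u_m}(\tilde y_{u_0})|\leq C2^{-\kappa n/8}.
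\]
Passing from $u_m$ to $t$ costs at most $2K2^{-n}$. Altogether
$|y_t-\tilde y_t|\leq C2^{-\kappa n/8}$, which is less than $2^{-\kappa n/10}$ for large
$n$.
\end{proof}

\subsection{Proof of Theorem \ref{Th-pos}}
\emph{Uniqueness.} Fix an integer $N\geq10/\kappa$, and let $n_k=N^k$. Since $a$ is
nondecreasing,
\[
\int_{16}^\infty a(2^{-u})\,\dd u\leq16N\sum_{k\geq0}n_k\,a(2^{-16n_k}).
\]
So \eqref{Test} implies that $\sum_kT_{n_k}=\infty$.

Fix a path of $Z$ for which Lemma \ref{Le-null} and Proposition \ref{Pr-scale} hold. Let
$y,\tilde y$ be solutions on $[s,1]$ with $y_s=\tilde y_s$. For all large $k$, a distance
of at most $2^{-n_k}$ between them remains at most $2^{-n_{k-1}}$ during the next
$T_{n_k}$ units of time. Apply this successively with the indices $m,m-1,\dots,k$. We find
\[
|y_t-\tilde y_t|\leq2^{-n_{k-1}}\qquad\text{for }
s\leq t\leq1\wedge\Big(s+\sum_{j=k}^mT_{n_j}\Big).
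\]
Letting $m\to\infty$ and then $k\to\infty$ gives $y=\tilde y$.

\emph{Existence.} By Lemma \ref{Le-null}, the functionals
$y\mapsto\int_s^tb_n(u,y_u+Z_u)\,\dd u$ converge uniformly on $K$-Lipschitz curves to the
corresponding functional for $b$. The limit is therefore continuous for uniform
convergence of curves. Let $y^n$ solve \eqref{ODE} with $b_n$ in place of $b$ and with a
given initial value. Every limit point of $(y^n)$ solves \eqref{ODE}. By uniqueness, the
whole sequence converges, so the solution is adapted. The same compactness argument shows
that the solution depends continuously on its initial value.

\emph{The flow property.} The flow identity follows from uniqueness. The process
$\hat Z_t=Z_{(1-t)-}-Z_{1-}$, $t\in[0,1)$, has the law of $-Z$, so it has the same
function $a$. A curve $y$ solves \eqref{ODE} if and only if $\hat y_t=y_{1-t}+Z_{1-}$
solves \eqref{ODE} with noise $\hat Z$ and drift $-b(1-t,\cdot)$. What we have proved
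holds for all initial values at once, so the random shift $Z_{1-}$ is harmless. Thus
\eqref{ODE} is also uniquely solvable backward in time, with continuous dependence on the
terminal value. Each $X_{s,t}$ is therefore a homeomorphism.

\emph{Removing the restrictions.} For a general bounded $b$, apply the above to the
countably many drifts $b\1_{\{|x|\leq L\}}$, $L\in\mathbb N$. This suffices because $Z$ is
bounded on $[0,1]$ and all solutions $y$ are Lipschitz with a common constant. Finally,
repeat the argument on each interval $[m,m+1]$. \qed

\section{Proofs of Theorems \ref{Th-neg} and \ref{Th-sing}}\label{S4}

In this section $Z$ is an arbitrary L\'evy process. Put
\[
m(r):=r+r\int_{r<|z|\leq1}|z|\,\nu(\dd z).
\]
Then $\int_0^1m(r)\,\dd r/r<\infty$ by Fubini's theorem, and $m(r)\to0$ as $r\to0$ by
dominated convergence. Splitting the L\'evy--Khintchine formula at $|z|=r$ and $|z|=1$
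gives
\begin{equation}\label{psi}
|\psi(\theta/r)|\leq Cr^{-2}\big(\theta\cdot\Sigma(r)\theta+m(r)\big),
\qquad|\theta|=1,\ r\in(0,1].
\end{equation}

\subsection{A random drift}\label{S41}
All three examples come from one construction. Suppose we are given, for $k\geq1$, sets
$\Theta_k$ of unit vectors and numbers $R_k\geq\e^{2^k}$, $q_k\geq4^{-k}$, $\mu_k\geq1$.
Assume that, for some $C_0\geq1$,
\begin{equation}\label{data}
\sum_k\mu_kq_k<\infty,\qquad|\psi(R_k\theta)|\leq C_0R_k^2q_k\quad(\theta\in\Theta_k).
\end{equation}
Choose $\eps_k\in(0,1]$ with $\eps_k\to0$ and $\sum_k\mu_kq_k\eps_k^{-2}<\infty$. Let
$\delta>0$ be a small absolute constant, and set
\[
\tau_k=\frac{\delta}{C_0R_k^2q_k},\qquad s_k=\eps_kR_k\tau_k,\qquad
N_k=\lceil\mu_k/s_k^2\rceil,\qquad t_k=\sum_{j\geq k}N_j\tau_j,\qquad T=t_1 .
\]
Since $R_kq_k\geq1$, we have $s_k\leq\delta$. Moreover
$N_k\tau_k\leq2C_0\delta^{-1}\mu_kq_k\eps_k^{-2}$, so $T<\infty$ and $t_k\downarrow0$.

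We call $[t_{k+1},t_k]$ \emph{stage} $k$, and divide it into $N_k$ \emph{steps} of length
$\tau_k$. Fix $0\leq\rho\in C_c^\infty(0,1)$ with $\int\rho=1$. On a step $[u,u+\tau_k]$
of stage $k$, define
\begin{equation}\label{drift}
b(t,x)=\eps_k\,\rho\Big(\frac{t-u}{\tau_k}\Big)\cos(R_k\theta\cdot x+\phi)\,v .
\end{equation}
The phase $\phi$ is uniform on $[0,2\pi)$, and it is independent of the direction
$\theta\in\Theta_k$. The unit vector $v$ is a function of $\theta$. The pairs
$(\theta,\phi)$ of different steps are independent of one another and of $Z$. Set $b=0$
for $t=0$ and for $t\geq T$.

Every realization of $b$ is bounded and continuous. It is smooth, with bounded
derivatives, on $[t,\infty)\times\R^d$ for each $t>0$. So the equation is uniquely
solvable, forward and backward, at positive times. Unless stated otherwise, $\E$ now
averages over both $Z$ and $b$.

Within a step we drop the index $k$. The noise enters through the quantity
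\[
\zeta:=\int_0^1\rho(w)\,\e^{\ii R\theta\cdot(Z_{u+\tau w}-Z_u)}\,\dd w .
\]
We have $|\zeta|\leq1$ and $|1-\E[\zeta\,|\,\theta]|\leq\tau|\psi(R\theta)|\leq\delta$.
Hence
\begin{equation}\label{zeta}
1-2\delta\leq\E\big[|\zeta|^2\,\big|\,\theta\big]\leq1 .
\end{equation}

\emph{Choice of the data for Theorem \ref{Th-neg}.} Let $h=a$ in part (a) and
$h=\tr\Sigma$ in part (b). In both cases $\int_0^1(h+m)\,\dd r/r<\infty$. For (b) this is
because $A=0$ and
\begin{equation}\label{Fubini}
\int_0^1\int_{|z|\leq r}|z|^2\,\nu(\dd z)\,\frac{\dd r}r
=\int_{|z|\leq1}|z|^2\log\frac1{|z|}\,\nu(\dd z).
\end{equation}
The interval $[\e^{-2^{k+1}},\e^{-2^k}]$ has measure $2^k$ for $\dd r/r$. So we can pick
$r_k$ in it in such a way that $\sum_k2^k(h+m)(r_k)<\infty$. We take
\begin{equation}\label{choice}
R_k=1/r_k\leq\e^{2^{k+1}},\qquad q_k=(h+m)(r_k)+4^{-k},\qquad\mu_k=640\cdot2^k .
\end{equation}

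\subsection{Shears: proof of Theorem \ref{Th-neg}(b)}
Let $\theta$ be uniform on the unit circle $\Theta_k$ of the plane
$\Pi=\operatorname{span}(e_1,e_2)$. Let $v=\theta^\perp$ be its rotation by $\pi/2$ in
$\Pi$. Then $b$ is divergence free, and \eqref{data} follows from \eqref{psi}.

\begin{lemma}\label{Le-shear}
Let two solutions start a step at given points with difference $D\in\Pi\setminus\{0\}$.
Their difference $D'$ at the end of the step lies in $\Pi\setminus\{0\}$, and
\[
\E|D'|^{-1}\leq\Big(1-\frac{s^2}{64}\Big)|D|^{-1}+Cs^2R .
\]
\end{lemma}

\begin{proof}
The drift does not change the coordinate $\theta\cdot X$. Hence, if $x$ and $x+D$ are the
starting points, then $D'=D+\eta\theta^\perp$ with
\[
\eta=\eps\tau\operatorname{Re}\Big(\e^{\ii(R\theta\cdot x+\phi)}
\big(\e^{\ii R\theta\cdot D}-1\big)\zeta\Big).
\]
In particular $|\eta|\leq s|D|$. Given $\theta$, the variable $\eta$ is symmetric, and
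\[
\E[\eta^2\,|\,\theta]=2\eps^2\tau^2\sin^2(R\theta\cdot D/2)\,\E[|\zeta|^2\,|\,\theta].
\]
Let $\omega$ be the angle between $\theta$ and $D$. Taylor's formula gives
\begin{equation}\label{Taylor}
\E|D'|^{-1}=|D|^{-1}+\frac{\E[\eta^2(3\sin^2\omega-1)]}{2|D|^3}+O(s^3)|D|^{-1}.
\end{equation}

Suppose first that $R|D|\leq\delta$. By \eqref{zeta},
$\E[\eta^2\,|\,\theta]=\frac12s^2|D|^2\cos^2\omega\,(1+O(\delta))$. The average of
$\cos^2\omega\,(3\sin^2\omega-1)$ over the circle is $\frac38-\frac12=-\frac18$. So the
right side of \eqref{Taylor} equals
\[
|D|^{-1}\Big(1-\frac{s^2}{32}+O(\delta s^2)\Big),
\]
which is at most $(1-s^2/64)|D|^{-1}$ for small $\delta$.

If $R|D|>\delta$, then \eqref{Taylor} gives $\E|D'|^{-1}\leq(1+Cs^2)|D|^{-1}$. The claim
follows because $|D|^{-1}<R/\delta$.
\end{proof}

Let $y^n$ and $\tilde y^n$ solve \eqref{ODE} from time $t_n$, with initial values $0$ and
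$r_ne_1$. Extend them as constants to $[0,t_n]$. For $k\leq n$ put
$V_k=\E|y^n_{t_k}-\tilde y^n_{t_k}|^{-1}$, so that $V_n=R_n$. Iterating Lemma
\ref{Le-shear} over the $N_k$ steps of stage $k$ gives, for some $C_1\geq1$,
\[
V_k\leq\e^{-10\cdot2^k}V_{k+1}+C_1R_k,\qquad k<n .
\]
Since $R_{k+1}\leq\e^{4\cdot2^k}$ and $R_k\geq2$, downward induction gives
$V_k\leq2C_1R_k$. In particular $V_1\leq2C_1R_1$ for every $n$. By Fatou's lemma we can
now fix a realization of $b$ and a subsequence along which
\begin{equation}\label{apart}
\sup_n\E|y^n_T-\tilde y^n_T|^{-1}<\infty .
\end{equation}
In \eqref{apart} the expectation is over $Z$ alone.

The curves $y^n,\tilde y^n$ are uniformly Lipschitz, so the triples $(Z,y^n,\tilde y^n)$
are tight. Let $(Z,y,\tilde y)$ be a limit in law. Since $b$ is bounded and continuous,
both $y$ and $\tilde y$ solve \eqref{ODE} with $y_0=\tilde y_0=0$. For each $t$, the
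increments of $Z$ after $t$ are independent of the triple up to time $t$. This holds for
each $n$, and it passes to the limit because $Z$ has no fixed discontinuities. Thus
$X=y+Z$ and $\tilde X=\tilde y+Z$ are weak solutions with the same filtration and the same
noise. By \eqref{apart} and Fatou's lemma, $X_T\neq\tilde X_T$ almost surely.

Now assume (A$_1$). The law of a solution is unique by Lemma \ref{Le-law}. The noise is a
function of the solution, so the joint law of solution and noise is unique as well. If
$F(Z)$ were a strong solution, it would follow that $X=F(Z)=\tilde X$, a contradiction.
(This last argument is due to Cherny \cite{Che}.) \qed

\subsection{Compressions: proof of Theorem \ref{Th-neg}(a)}
We now take $\Theta_k=\{\theta_k\}$ and $v=\theta_k$. During stage $k$, the coordinate
$\theta_k\cdot X$ solves a closed scalar equation, and the components of $y$ orthogonal to
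$\theta_k$ are constant. For a step $[u,u+\tau]$, let $f:\R\to\R$ be the backward map,
which sends $\theta\cdot X_{u+\tau}$ to $\theta\cdot X_u$. It is increasing, and it
depends only on the phase and on the increments of $Z$ in that step. Maps of different
steps are therefore independent.

\begin{lemma}\label{Le-compress}
Let $\xi\in\R$, $D>0$ and $D'=f(\xi+D)-f(\xi)$. Then $\E D'=D$. If $RD\leq\delta$, then
\[
\E\sqrt{D'}\leq\Big(1-\frac{s^2}{64}\Big)\sqrt D .
\]
Consequently, $\E\sqrt{f'(\xi)}\leq1-s^2/64$.
\end{lemma}

\begin{proof}
The displacement $f(\xi)-\xi$ depends on $(\xi,\phi)$ only through $R\xi+\phi$ modulo
$2\pi$. Its average over $\phi$ is therefore independent of $\xi$, and $\E D'=D$.

Let $\xi_t$ be the scalar solution with $\xi_{u+\tau}=\xi$. Then
\[
f'(\xi)=\exp\Big(\eps R\int_u^{u+\tau}\rho\Big(\frac{t-u}\tau\Big)\sin(R\xi_t+\phi)\,\dd t\Big),
\qquad R\xi_t=R\xi-R\theta\cdot(Z_{u+\tau}-Z_t)+O(s).
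\]
Hence
\[
f'(\xi)=1+s\operatorname{Im}\big(\e^{\ii(R\xi+\phi)}\hat\zeta\big)+O(s^2),
\qquad\hat\zeta:=\e^{-\ii R\theta\cdot(Z_{u+\tau}-Z_u)}\zeta .
\]
If $RD\leq\delta$, it follows that $D'=D(1+\eta)$ with
$\eta=s\operatorname{Im}(\e^{\ii(R\xi+\phi)}\hat\zeta)+O(\delta s)$. For small $\delta$ we
have $|\eta|\leq2s$, and \eqref{zeta} gives $\E\eta^2\geq s^2/4$. We also know that
$\E\eta=0$. The inequality $\sqrt{1+\eta}\leq1+\eta/2-\eta^2/8+C|\eta|^3$ now proves the
second claim. The third follows by letting $D\to0$.
\end{proof}

The weakest direction of the noise may rotate with the scale. We choose the $\theta_k$ to
follow it, while keeping consecutive directions away from a right angle. Let $\theta_1$ be
a unit eigenvector of $\Sigma(r_1)$ with eigenvalue $a(r_1)$. Given $\theta_k$, let $e$ be
a unit eigenvector of $\Sigma(r_{k+1})$ with eigenvalue $a(r_{k+1})$ and
$e\cdot\theta_k\geq0$. Put
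\[
\theta_{k+1}=\frac{e+2^{-k}\theta_k}{|e+2^{-k}\theta_k|}.
\]
Then $\theta_k\cdot\Sigma(r_k)\theta_k\leq Cq_k$, so \eqref{data} holds. Moreover,
\begin{equation}\label{angle}
\theta_k\cdot\theta_{k+1}\geq2^{-k-1}.
\end{equation}

Let $X$ be the backward solution on $(0,T]$ with $X_T=0$. Since $X-Z$ is Lipschitz, $X$
extends to a solution on $[0,T]$. We will construct a second solution starting from
$X_0$. Put $\ell_k=\exp(-2^{k+2})$.

\emph{Step 1: each stage repels.} Run the scalar equation of stage $k$ backward, starting
from $\theta_k\cdot X_{t_k}$ and from one of the points $\theta_k\cdot X_{t_k}\pm\ell_k$.
These starting points are independent of the maps of stage $k$. Let $D_i$ be the distance
between the two solutions after $i$ steps. By Lemma \ref{Le-compress}, $(D_i)$ is a
positive martingale, so
\[
\PP\big(\max_iR_kD_i>\delta\big)\leq R_k\ell_k/\delta\leq\delta^{-1}\e^{-2^{k+1}}.
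\]
By the same lemma, $(1-s_k^2/64)^{-i}\sqrt{D_i}$ is a supermartingale up to the first time
at which $R_kD_i>\delta$. Therefore
\[
\PP\big(\max_iR_kD_i\leq\delta,\ D_{N_k}>\ell_{k+2}\big)
\leq\ell_{k+2}^{-1/2}\,\e^{-10\cdot2^k}=\e^{-2^{k+1}}.
\]
By the Borel--Cantelli lemma there is, almost surely, an index $k_1$ such that
$D_{N_k}\leq\ell_{k+2}$ for both signs and all $k\geq k_1$. The scalar maps are
increasing. So for $k\geq k_1$, every solution $Y$ on stage $k$ satisfies
\begin{equation}\label{repel}
|\theta_k\cdot(Y-X)_{t_{k+1}}|>\ell_{k+2}
\quad\Longrightarrow\quad|\theta_k\cdot(Y-X)_{t_k}|>\ell_k .
\end{equation}

\emph{Step 2: shooting.} Fix $n>k_1$. For $w\in[0,\ell_n]$, let $Y^w$ be the solution with
$Y^w_{t_n}=X_{t_n}+w\theta_n$, and put $E_k(w)=(Y^w-X)_{t_k}$. We claim that for each
$k\in[k_1,n]$ there is $w_k\in(0,\ell_n]$ such that
\begin{equation}\label{arc}
\max_{w\leq w_k}|E_k(w)|\leq2\ell_k,\qquad
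\min_\pm|E_k(w_k)\pm\ell_k\theta_k|\leq2\ell_{k+1}.
\end{equation}
For $k=n$, take $w_n=\ell_n$. Suppose that \eqref{arc} holds for $k+1$. By \eqref{angle}
and the identity $\ell_{k+2}=\ell_{k+1}^2$,
\[
|\theta_k\cdot E_{k+1}(w_{k+1})|\geq2^{-k-1}\ell_{k+1}-2\ell_{k+2}>\ell_{k+2}.
\]
So $|\theta_k\cdot E_k(w_{k+1})|>\ell_k$ by \eqref{repel}. The function $E_k$ is
continuous and $E_k(0)=0$. Let $w_k<w_{k+1}$ be the first $w$ at which
$|\theta_k\cdot E_k(w)|=\ell_k$. The component of $E_k(w)$ orthogonal to $\theta_k$ equals
that of $E_{k+1}(w)$, so its length is at most $2\ell_{k+1}$ for $w\leq w_k$. This proves
\eqref{arc}.

For each $n>k_1$ we have thus found a solution that is within $\ell_n$ of $X$ at time
$t_n$, and at distance at least $\ell_{k_1}$ from $X$ at time $t_{k_1}$. The
Arzel\`a--Ascoli theorem and the continuity of $b$ give a solution $Y\neq X$ on $[0,T]$
with $Y_0=X_0$. This happens for almost every pair $(b,Z)$. By Fubini's theorem, we can
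fix $b$ so that it happens for almost every path of $Z$.

Finally, suppose that for such a path there were homeomorphisms $X_t(\cdot)$ whose
trajectories solve \eqref{SDE}. Since $X_T(\cdot)$ is onto and solutions are unique at
positive times, both $X$ and $Y$ would be trajectories of this family. They start from the
same point, so they would coincide. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{Th-sing}}
Let $\theta$ be a unit vector with $A\theta=0$. Then
$\theta\cdot\Sigma(r)\theta+m(r)\to0$ as $r\to0$. Choose $r_k\leq\e^{-2^k}$ at which this
quantity is at most $4^{-k}$. Use the construction of Section \ref{S41} with
\[
R_k=1/r_k,\qquad q_k=4^{-k},\qquad\mu_k=1,\qquad\Theta_k=\{\theta\},\qquad v=\theta .
\]
Lemma \ref{Le-compress} applies, since its proof does not use \eqref{choice}.

Let $f_k$ be the scalar backward map from time $T$ to time $t_k$, and let
$f_\infty=\lim_kf_k$. By Theorem \ref{Th-pos}, $f_\infty$ is an increasing homeomorphism
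and $\theta\cdot X_{0,T}(x)=f_\infty^{-1}(\theta\cdot x)$. For $\xi\in\R$ and $h>0$, the
quotients $Q_k(h)=(f_k(\xi+h)-f_k(\xi))/h$ form a positive martingale in $k$. Hence
$\E\sqrt{Q_\infty(h)}\leq\E\sqrt{Q_k(h)}$. Let $h\to0$, and use Fatou's lemma on the left
and bounded convergence on the right. With Lemma \ref{Le-compress} this gives
\[
\E\liminf_{h\to0}\sqrt{Q_\infty(h)}\leq\E\sqrt{f_k'(\xi)}\leq\e^{-(k-1)/64}
\qquad\text{for every }k .
\]
So, almost surely, $f_\infty'=0$ almost everywhere. Then $f_\infty$ maps a set of full
measure onto a null set, and $f_\infty^{-1}$ is not locally absolutely continuous. Thus
$X_{0,T}\notin W^{1,1}_{\rm loc}$. By Fubini's theorem we can fix a realization of $b$ for
which this holds almost surely. \qed

\subsection{Proof of Corollary \ref{Cor}}
By Theorem \ref{Th-pos}, (i) implies (ii)--(v). By Theorem \ref{Th-neg}(a), each of (ii)
and (iii) implies (i). Under (A$_2$) we have $a\asymp\tr\Sigma$, so (i) is equivalent to
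(vi) by \eqref{Fubini}. If $d\geq2$ and (vi) fails, then (iv) and (v) fail by Theorem
\ref{Th-neg}(b). \qed

\end{document}
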